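\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,mathrsfs,enumitem,hyperref}
\setenumerate[1]{label=(\roman*)}

\newtheoremstyle{thm}{}{}{\itshape}{}{\bfseries}{.}{5pt}{\thmnumber{(#2)} \thmname{#1}}
\newtheoremstyle{pt}{}{}{\normalfont}{}{\bfseries}{}{5pt}{\thmnumber{(#2)}\thmnote{ #3.}}
\theoremstyle{thm}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{pt}
\newtheorem{point}[subsection]{}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Kb}{{\overline K}}
\newcommand{\calO}{\mathcal O}
\newcommand{\calC}{\mathcal C}
\newcommand{\calM}{\mathcal M}
\newcommand{\calP}{\mathcal P}
\newcommand{\calT}{\mathcal T}
\newcommand{\m}{\mathfrak m}
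\newcommand{\Vmin}{V_{\mathrm{min\text{-}tr}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\lcm}{lcm}

\title[Monodromy group schemes]{Monodromy group schemes, reduced fibers, and wild forms of discs and annuli}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14G22 (primary) and 14E22, 14L15, 14D23 (secondary)}

\begin{document}

\begin{abstract}
Let $K$ be a complete discretely valued field with algebraically closed residue field. A normal model of a geometrically integral $K$-variety acquires a reduced special fiber after a finite base change and a normalization, and a virtual disc or annulus becomes trivial after a finite base change. In this paper we describe all the extensions of $K$ that achieve this, with no tameness assumption. They are governed by a canonical finite group scheme $G$, in general not reduced, which acts faithfully on the geometric reduction. Their degrees are exactly the multiples of the order of $G$, there is a smallest one if and only if $G$ is \'etale, and Abhyankar's lemma holds if and only if $G$ is diagonalizable. We then compute $G$ for the minimal triangulation of a curve, decide when it is diagonalizable for components of a regular model, and extend to wild ramification the classification of tame forms of open polydiscs and of annuli with two ends. Finally, we obtain a sharp valuative criterion for proper stacks with arbitrary finite stabilizers.
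\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $K$ be a complete discretely valued field, with valuation ring $R$, uniformizer $\pi$, and algebraically closed residue field $k$ of characteristic exponent $p$. Many objects defined over $K$ have a good model only after a finite extension of $K$. This paper is about the set of extensions over which such a model exists.

The best known case is that of a smooth, projective, and geometrically connected curve $C$ of genus at least $2$. By the theorem of Deligne and Mumford \cite{DM69}, it has semi-stable reduction over some finite extension of $K$. There is a smallest such extension $L$, and $\Gal(L|K)$ acts faithfully on the stable reduction \cite[Theorem 10.4.44]{Liu02}. When $L|K$ is tame, results of T.~Saito \cite{Sai87} and Halle \cite{Hal10} identify $[L:K]$ with the least common multiple of the multiplicities of the principal components of the minimal regular model of $C$ with strict normal crossings (snc).

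Fantini and Turchetti \cite{FT19} reduced the study of $L$, in the wild case as well, to local problems on the Berkovich analytification of $C$. That space has a \emph{minimal triangulation} $\Vmin$, a finite set of type 2 points whose complement consists of \emph{virtual discs} and \emph{virtual annuli}, that is of spaces that become unions of open discs and annuli over a finite separable extension. They showed that $L$ is the smallest extension that trivializes all these pieces, and also the smallest one over which all the points of $\Vmin$ have multiplicity one.

These local problems make sense for any virtual disc or annulus and for any type 2 point, and they have analogues in every dimension. By Epp's theorem \cite{Epp73,Kuh03} and the reduced fiber theorem \cite{BLR95}, the multiplicities of any model of a geometrically integral variety can be removed by a finite extension of $K$. Let us call \emph{splitting field} any finite extension that removes the given multiplicities, or trivializes the given virtual disc or annulus.

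\medskip
\noindent{\bf Question:} Which finite extensions of $K$ are splitting fields?
\medskip

If there is a tame splitting field, the answer is given by Abhyankar's lemma: the splitting fields are the extensions whose degree is divisible by a certain integer, which for a model is the least common multiple of its multiplicities. Tame forms of discs, polydiscs, and annuli have been studied by Ducros \cite{Duc13}, Schmidt \cite{Sch15}, Chapuis \cite{Cha17}, and Fantini and Turchetti \cite{FT18}.

In the wild case every part of this answer fails. The degree of an extension does not tell whether it is a splitting field, and the least possible degree can exceed the least common multiple of the multiplicities. Moreover, unlike for semi-stable reduction, there is in general no smallest splitting field, and hence no Galois group to study. For instance, the virtual disc $\{|T^p-\pi|<|\pi|\}$ of \cite[3.8]{Duc13} is trivialized by every extension of degree $p$. The proofs of Epp's theorem produce a splitting field through a sequence of choices, and to our knowledge no general description of the set of splitting fields, or even of their degrees, was available.

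\medskip

In this paper we show that a complete theory exists once the Galois group is replaced by a finite group scheme. Our main result is the following.

\medskip
\noindent{\bf Theorem (see Theorems~\ref{thm_main} and~\ref{thm_abhyankar}).}
{\it Consider a normal model of a geometrically integral $K$-variety, a geometrically reduced $K$-affinoid space, or a form of an open polydisc or annulus. There is a canonical finite $k$-group scheme $G$, acting faithfully on its geometric reduction, with the following properties, where $d$ is the order of $G$.
\begin{enumerate}
\item There is a unit $u$ of $R[[s,w_1,\ldots,w_r]]$ such that the splitting fields are the extensions in whose maximal ideal the equation $\pi=u(s,w)\,s^d$ has a solution.
\item The degrees of the splitting fields are exactly the multiples of $d$. One separable splitting field minimizes both the degree and the valuation of the different.
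\item The intersection of all splitting fields is Galois with group $G(k)$. It is a splitting field if and only if $G$ is \'etale.
\item We have $G\cong U\rtimes\mu_\nu$, with $U$ unipotent and $\nu\geqslant1$ possibly divisible by $p$. Every extension of degree divisible by $d$ is a splitting field if and only if $U$ is trivial.
\end{enumerate}}
\medskip

We call $G$ the \emph{monodromy group scheme}. For curves, it puts the minimal triangulation and the principal components on the same footing. Say that a component $D$ of a snc model $\calC$ is \emph{degenerate} if $p>1$, the divisor $\calC_k$ is divisible by $p$ in a neighborhood of $D$, and $\calO(\frac1p\calC_k)|_D$ is trivial.

\medskip
\noindent{\bf Theorem (see Theorem~\ref{thm_curves}).}
{\it The monodromy group scheme of $\Vmin$ is $\Gal(L|K)$. That of a set of components of a snc model of $C$ is diagonalizable if and only if none of them is degenerate. It is then $\mu_m$, where $m$ is the least common multiple of their multiplicities.}
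\medskip

Thus, when no principal component is degenerate, the integer of Saito and Halle is the order of a monodromy group scheme in the wild case too. This group scheme is in general different from $\Gal(L|K)$.

We then turn to virtual discs and annuli. The first two assertions below contain the classification of tame forms of open polydiscs and of annuli with two ends given in \cite{Duc13,FT18}, in the case of our field $K$. The last one identifies the discs that occur for curves with potentially good reduction.

\medskip
\noindent{\bf Theorem (see Theorems~\ref{thm_forms} and~\ref{thm_etale_discs}).}
{\it A form of an open polydisc has diagonalizable monodromy if and only if it is a product of fractional discs and of at most one disc $\{|T^q-\pi|<|\pi|\}$, with $q$ a power of $p$. A form of an annulus with two ends has diagonalizable monodromy if and only if it is a fractional annulus. A form of the open disc has \'etale monodromy if and only if it is a component of the complement of the minimal triangulation of a curve of genus at least $2$ with potentially good reduction.}
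\medskip

The same theory applies to moduli problems. For tame stacks, the following result is a consequence of the valuative criterion of Bresciani and Vistoli \cite{BV24}, who also showed that their criterion fails for wild stacks.

\medskip
\noindent{\bf Theorem (see Theorem~\ref{thm_stacks}).}
{\it Let $\xi$ be a $K$-point of a proper algebraic stack over $R$ with finite diagonal. The extensions over whose valuation rings $\xi$ extends are described as in the first theorem by a subgroup scheme of the automorphism group scheme of the limit $\xi_0$ of $\xi$. In particular, one of them is separable of degree dividing the order of $\underline{\Aut}(\xi_0)$.}
\medskip

To prove these results we encode each problem in a Galois-invariant norm, and we study the orthonormal frames of this norm. Over a Galois splitting field they form a smooth scheme. Its quotient by the Galois group is a wild quotient, but it is regular, because $\GL_n(R)$ acts transitively on the closed points of its special fiber. This one regular scheme detects all splitting fields, and $G$ is the stabilizer of a point of its special fiber. Deducing regularity from homogeneity is an idea that we take from the theory of torsors under abelian schemes \cite{LM83}, \cite[\S8]{LLR04}. The definition of $G$ by matrix coefficients is a semilinear analogue of the effective models of group actions of Raynaud, Abramovich, and Romagny \cite{Ray99,Abr12,Rom12}.

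Our results have two limits. We use the existence of one splitting field and do not reprove it. We also give no formula for $L$ in terms of a snc model of $C$. Section~\ref{sec_examples} contains examples of the wild phenomena described above.

\medskip
\noindent{\bf (Notation)} We fix an algebraic closure $\Kb$ of $K$, with its absolute value and with the valuation $v$ such that $v(\pi)=1$. An \emph{extension} $K'$ of $K$ is a finite subextension of $\Kb$, not necessarily separable. It is totally ramified, and we denote its valuation ring by $R_{K'}$. When $p=1$ we agree that no integer is divisible by $p$. The \emph{order} $|G|$ of a finite $k$-group scheme $G$ is $\dim_k\calO(G)$. Affinoid spaces are strictly affinoid.

\section{Norms and their splitting fields}

In this section we introduce a linear framework that contains all the situations considered in the paper.

\begin{point}[Splitting fields]\label{pt_norms}
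Let $A$ be a nonzero $K$-vector space, possibly of infinite dimension. Let $\|\cdot\|$ be a non-archimedean norm on the $\Kb$-vector space $A_\Kb=A\otimes_K\Kb$ that is invariant under $\Aut(\Kb|K)$. We write $A^\circ_{K'}$ for the closed unit ball of $A_{K'}$. The \emph{geometric reduction} of $A$ is the $k$-vector space
\[
\widetilde A=\{f\in A_\Kb \mid \|f\|\leqslant1\}\,/\,\{f\in A_\Kb\mid \|f\|<1\}.
\]
A family $(e_i)$ is \emph{orthogonal} if $\|\sum\lambda_ie_i\|=\max|\lambda_i|\|e_i\|$ for all $\lambda_i\in\Kb$, and \emph{orthonormal} if moreover $\|e_i\|=1$.

An extension $K'$ is a \emph{splitting field} if, for every finite-dimensional subspace $W$ of $A$, the space $W_{K'}$ has an orthonormal basis. The orthonormal bases of $W_{K'}$ are then the $R_{K'}$-bases of $W^\circ_{K'}$. Since a saturated submodule of $W^\circ_{K'}$ is a direct summand, every subspace of $W_{K'}$ has an orthonormal basis, which can be completed to one of $W_{K'}$.

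Extensions and conjugates of splitting fields are splitting fields. We say that the norm is \emph{potentially split} if it has a separable splitting field, and hence a Galois one.
\end{point}

\begin{lemma}\label{lem_reduced}
Assume that $A$ is a commutative $K$-algebra, that the norm is submultiplicative and power-multiplicative, and that $A^\circ_{K'}$ is integral over $A^\circ_K$ for every extension $K'$. Then $K'$ is a splitting field if and only if $A^\circ_{K'}\otimes_{R_{K'}}k$ is reduced. In this case that ring is $\widetilde A$.
\end{lemma}

\begin{proof}
By power-multiplicativity, $A^\circ_{K'}\otimes k$ is reduced if and only if $\|A_{K'}\|\subset|K'|$. This holds if $K'$ is a splitting field, and the last assertion is then clear.

Conversely, assume that $A^\circ_{K'}\otimes k$ is reduced, and let $K''$ be an extension of $K'$. The flat $R_{K''}$-algebra $A^\circ_{K'}\otimes_{R_{K'}}R_{K''}$ has the same reduced special fiber, so it is integrally closed in $A_{K''}$. It is therefore equal to $A^\circ_{K''}$, and $\|A_{K''}\|\subset|K''|$. If $W\subset A$ has finite dimension, then $W^\circ_{K'}$ is a lattice because $K'$ is complete. Any of its bases is a basis of $W^\circ_{K''}$ for every $K''$, and so it is orthonormal.
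\end{proof}

\begin{point}[Divisorial points]\label{pt_divisorial}
Let $X$ be a geometrically integral $K$-variety. A \emph{divisorial point} $x$ of $X$ is the absolute value on $K(X)$, extending that of $K$, defined by a component of the special fiber of a normal $R$-model of $X$. Its \emph{multiplicity} $m(x)$ is the multiplicity of this component, that is the index of $|K^\times|$ in the value group of $x$. On a curve these are the type 2 points.

Let $V$ be a finite nonempty set of divisorial points. Put $A=K(X)$ and $\|f\|=\max|f(y)|$, where $y$ runs over the extensions to $\Kb(X)$ of the points of $V$. Lemma~\ref{lem_reduced} applies, and shows that $K'$ is a splitting field if and only if all the points of $X_{K'}$ above $V$ have multiplicity one. If $V$ is the set of all components of a normal model, this means that the normalized base change of the model to $R_{K'}$ has reduced special fiber. The ring $\widetilde A$ is then the ring of rational functions on this fiber.

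The reduced fiber theorem provides a separable splitting field for every geometrically reduced affinoid algebra with its supremum norm \cite[Theorem 1.3]{BLR95}. Applying it to the completions of the affine open subsets of a model, we see that the norm attached to $V$ is potentially split.
\end{point}

\begin{point}[Semi-affinoid spaces]\label{pt_semiaffinoid}
Let $X$ be a geometrically reduced semi-affinoid $K$-analytic space, and let $\calO^\circ(X)$ be its ring of functions bounded by $1$. We endow $A=\calO^\circ(X)[1/\pi]$ with the supremum norm. By \cite[Lemma 2.2]{FT18} and its proof, $\calO^\circ(X_{K'})$ is the integral closure of $\calO^\circ(X)\otimes_RR_{K'}$ in $A_{K'}$, and it determines $X_{K'}$. Lemma~\ref{lem_reduced} thus applies again. The norm is potentially split if $X$ is affinoid, by the theorem just quoted. It is also potentially split if $X$ becomes a finite disjoint union of open unit polydiscs or of annuli over a separable extension.
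\end{point}

\section{Frames and the monodromy group scheme}

In this section we construct the monodromy group scheme. We fix a vector space $A$ with a potentially split norm, and a Galois splitting field $L$, with group $\Gamma$ and uniformizer $\varpi$. Since $\Gamma$ acts trivially on $k$, it acts $k$-linearly on $\widetilde A$. We denote this action by $\rho$.

\begin{point}[The frame scheme]\label{pt_frames}
Let $W\subset A$ be a subspace of finite dimension $n\geqslant1$. Choose an orthonormal basis $e=(e_1,\ldots,e_n)$ of $W_L$. As the norm is invariant, we have
\[
\sigma(e)=e\,c(\sigma),\qquad c(\sigma)\in\GL_n(R_L),\qquad c(\sigma\tau)=c(\sigma)\,\sigma(c(\tau))
\]
for $\sigma,\tau\in\Gamma$. Let $\mathrm{Fr}(W)$ be the $K$-variety of bases of $W$, on which $\GL_n$ acts on the right. Over $L$ the universal basis can be written $e\,Y$, where $Y$ is a matrix of functions. Since the universal basis is defined over $K$, we have $\sigma(Y)=c(\sigma)^{-1}Y$. Hence $\Gamma$ preserves the ring $B=R_L[Y,\det Y^{-1}]$. We set
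\[
\calP=\Spec B\cong\GL_{n,R_L},\qquad \calT=\Spec B^\Gamma,
\]
and we call $\calT$ the \emph{frame scheme} of $W$.

The scheme $\calT$ is normal, flat, and of finite type over $R$, its generic fiber is $\mathrm{Fr}(W)$, and $\calP\to\calT$ is finite. Since invariants commute with flat base change, $\GL_{n,R}$ acts on $\calT$. The ring $B^\Gamma$ consists of the functions on $\mathrm{Fr}(W)$ that are bounded by $1$ on the orthonormal bases of $W_\Kb$, so $\calT$ depends neither on $e$ nor on $L$. As $B$ is integral over $B^\Gamma$, for every extension $K'$ we have
\begin{equation}\label{eq_points}
\calT(R_{K'})=\{\text{orthonormal bases of }W_{K'}\}.
\end{equation}

Let $E$ be the reduced special fiber of $\calT$. The scheme $\calP_k=\Spec B/\varpi B$ is the variety of bases of $\widetilde W$, and $\calP\to\calT$ induces a finite surjective equivariant morphism $\varphi\colon\calP_k\to E$. It sends the reduction of an orthonormal basis to its specialization in $\calT$, so it is also independent of all choices. We denote by $z\in E(k)$ the specialization of $e$.
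\end{point}

\begin{proposition}\label{prop_regular}
The scheme $\calT$ is regular, and $E$ is smooth and irreducible. Let $d$ be the multiplicity of $E$ in $\calT_k$ and put $r=n^2$. Then
\[
\widehat\calO_{\calT,z}\cong R[[s,w_1,\ldots,w_r]]/(F),\qquad F=\pi-u(s,w)\,s^d,
\]
where $u$ is a unit. Moreover, the partial derivatives of $F$ generate the ideal $(s^\delta)$ of this ring, for some $\delta\geqslant0$.
\end{proposition}

\begin{proof}
Since $\varphi$ is surjective, $E$ is irreducible and $\GL_n(R)$ acts transitively on $E(k)$. In particular $E$ is smooth, of dimension $r$. The regular locus of $\calT$ is open because $R$ is excellent. It contains the generic fiber, and by normality it contains the generic point of $E$. It therefore contains one closed point of $E$, hence all of them, and so it is the whole of $\calT$.

Choose a local equation $s$ of $E$ at $z$, and complete it to a regular system of parameters $(s,w)$. We obtain a surjection $R[[s,w]]\to\widehat\calO_{\calT,z}$, whose kernel contains an element $F$ of the stated form. The ring $R[[s,w]]/(F)$ is regular of dimension $r+1$, so $F$ generates the kernel.

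The partial derivatives of $F$ generate the completion of the $r$-th Fitting ideal of $\Omega_{\calT/R}$. This ideal is trivial on the smooth generic fiber. Near the generic point of $E$ it is thus a power of the ideal of $E$. Both ideals are invariant under $\GL_n(R)$, so they agree everywhere.
\end{proof}

\begin{point}[The ring of coefficients]\label{pt_coefficients}
We identify $L\otimes_KL$ with $\Map(\Gamma,L)$ by sending $a\otimes b$ to the function $\sigma\mapsto a\,\sigma(b)$. Let $H_W$ be the subring of $\Map(\Gamma,R_L)$ generated by $R_L\otimes_RR_L$ and by the entries of $c$ and $c^{-1}$. It does not depend on $e$, since a change of basis replaces $c(\sigma)$ by $b^{-1}c(\sigma)\sigma(b)$ with $b\in\GL_n(R_L)$. We put
\[
G_W=\Spec H_W/(\varpi\otimes1,\,1\otimes\varpi).
\]
The two maps from $R_L$ to $\calO(G_W)$ coincide and factor through $k$. Hence $G_W$ is a finite $k$-scheme, and $c$ defines a closed immersion of $G_W$ into $\GL_{n,k}=\GL(\widetilde W)$.
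\end{point}

\begin{proposition}\label{prop_stabilizer}
The scheme $G_W$ is the stabilizer of $z$ in $\GL_{n,k}$, and its order is $d$. The morphism $\varphi$ identifies $E$ with $G_W\backslash\calP_k$. In particular, the subgroup scheme $G_W$ of $\GL(\widetilde W)$ does not depend on $L$.
\end{proposition}

\begin{proof}
The morphism $\calP\to\calT$ is finite and surjective between regular integral schemes, so it is flat. Thus $B\otimes_{B^\Gamma}B$ has no $\pi$-torsion. Since $\calP\to\calT$ is a $\Gamma$-torsor on the generic fiber, the map
\[
B\otimes_{B^\Gamma}B\longrightarrow\Map(\Gamma,B),\qquad b\otimes b'\longmapsto\big(\sigma\mapsto b\,\sigma(b')\big)
\]
is injective. Its image is generated over $B$ by the functions $\sigma\mapsto\sigma(a)$, for $a\in R_L$, and by the entries of $c^{-1}Y$ and of its inverse. As $Y$ is invertible over $B$, this image is $B\otimes_{R_L}H_W$. Reducing modulo $\varpi\otimes1$ and $1\otimes\varpi$, we obtain an isomorphism
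\[
\calP_k\times G_W\stackrel{\sim}{\longrightarrow}\calP_k\times_E\calP_k,\qquad(Y,g)\longmapsto(Y,g^{-1}Y).
\]
Now $\varphi$ is the orbit map $Y\mapsto z\cdot Y$. Taking $Y=1$ shows that inversion maps $G_W$ isomorphically onto the stabilizer of $z$, so $G_W$ is this stabilizer. An orbit map onto a reduced scheme is faithfully flat, and hence $E=G_W\backslash\calP_k$ and $\deg\varphi=|G_W|$.

The generic point of $\calP_k$ is the only point of $\calP$ above the generic point of $E$, and its ramification index is $[L:K]/d$. Since $\calP\to\calT$ is finite and flat of degree $[L:K]$, we conclude that $\deg\varphi=d$.
\end{proof}

\begin{point}[The monodromy group scheme]\label{pt_monodromy}
If $W\subset W'$, we can complete $e$ to an orthonormal basis of $W'_L$. This shows that $H_W\subset H_{W'}$, that $G_{W'}$ preserves $\widetilde W$, and that the resulting morphism $G_{W'}\to G_W$ is the restriction homomorphism. The union $H$ of the rings $H_W$ is a submodule of the noetherian $R_L$-module $\Map(\Gamma,R_L)$. Therefore $H=H_W$ for some $W$, and then also for all bigger ones. We call these subspaces \emph{large}.

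The \emph{monodromy group scheme} of $A$ is
\[
G=\varprojlim_WG_W=\Spec H/(\varpi\otimes1,\,1\otimes\varpi).
\]
It is a finite $k$-group scheme, independent of $L$, and equal to $G_W$ for every large $W$. It acts faithfully on $\widetilde A=\bigcup\widetilde W$.
\end{point}

\begin{lemma}\label{lem_properties}
We have $G(k)=\rho(\Gamma)$. If $A$ is a $K$-algebra and the norm is submultiplicative, then $G$ acts on $\widetilde A$ by algebra automorphisms.
\end{lemma}

\begin{proof}
The ring $\Map(\Gamma,R_L)$ is integral over $H$. Hence the $k$-points of $G$ are given by evaluation at the elements $\sigma$ of $\Gamma$, followed by reduction. The reduction of $c(\sigma)$ is the matrix of $\rho(\sigma)$, which proves the first assertion.

For the second, choose $W'$ containing all products of two elements of $W$, and let $c'$ be its cocycle. The matrix $\mu$ of the multiplication $W_L\otimes W_L\to W'_L$ has entries in $R_L$ and satisfies $c'(\sigma)\,\sigma(\mu)=\mu\,(c(\sigma)\otimes c(\sigma))$. In $\calO(G)$ this becomes $c'\widetilde\mu=\widetilde\mu\,(c\otimes c)$, as required.
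\end{proof}

The next lemma shows that a single frame scheme detects all splitting fields.

\begin{lemma}\label{lem_descent}
Let $\calT$ be the frame scheme of a large subspace $W$, and let $K'$ be an extension of $K$. Put $L'=LK'$ and $\Gamma'=\Gal(L'|K')\subset\Gamma$. The following are equivalent:
\begin{enumerate}
\item $K'$ is a splitting field;
\item $\calT(R_{K'})$ is nonempty;
\item the restriction map $H\to\Map(\Gamma',L')=L'\otimes_{K'}L'$ takes its values in the subring $\Lambda=R_{L'}\otimes_{R_{K'}}R_{L'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq_points}, (i) implies (ii). Assume (ii). Then $e\,b$ is fixed by $\Gamma'$ for some $b\in\GL_n(R_{L'})$, so that $c(\sigma)=b\,\sigma(b)^{-1}$ for $\sigma\in\Gamma'$. The entries of $c$ and $c^{-1}$ thus restrict to elements of $\Lambda$. As $H=H_W$, this gives (iii).

Assume (iii), and let $W'$ be any finite-dimensional subspace of $A$. The restriction of its cocycle to $\Gamma'$ is an invertible matrix over $\Lambda$. This is the matrix, in an orthonormal basis, of the canonical descent datum on $W'_{L'}$ relative to $L'|K'$. That descent datum therefore induces one on the lattice $(W')^\circ_{L'}$ relative to $R_{L'}|R_{K'}$. By faithfully flat descent, this lattice is generated by an $R_{K'}$-lattice of $W'_{K'}$. Any basis of the latter is orthonormal, which proves (i).
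\end{proof}

\section{Splitting fields and ramification}

In this section we prove our main result and determine when Abhyankar's lemma holds. We keep the notation of the previous section, and $W$ is always a large subspace.

\begin{theorem}\label{thm_main}
Let $A$ be a $K$-vector space with a potentially split norm, let $G$ be its monodromy group scheme, and let $d=|G|$. Then:
\begin{enumerate}
\item There is a unit $u$ of $R[[s,w_1,\ldots,w_r]]$ such that an extension $K'$ is a splitting field if and only if the equation $\pi=u(s,w)\,s^d$ has a solution in the maximal ideal of $R_{K'}$.
\item The degrees of the splitting fields are exactly the positive multiples of $d$. There is a separable splitting field of degree $d$ whose different has the smallest valuation among all splitting fields.
\item The intersection $L_0$ of all splitting fields is also the intersection of the separable ones of degree $d$. It is Galois over $K$ with group $G(k)$, and it is a splitting field if and only if $G$ is \'etale.
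\item We have $G\cong U\rtimes\mu_\nu$ for a unipotent group scheme $U$ and an integer $\nu\geqslant1$.
\end{enumerate}
\end{theorem}

\begin{point}
For the last part we need a character of $G$. The action and the projection $\calT\times_R\GL_n\to\calT$ are smooth, so both pull $E$ back to the reduced special fiber. The ideal $I$ of $E$ is therefore $\GL_{n,R}$-equivariant. The stabilizer $G$ of $z$ acts on the line $I/\m_zI$ through a character, which we denote by $\chi$.
\end{point}

\begin{lemma}\label{lem_diagonalizable}
Let $\mu_m$ be a subgroup scheme of $G$. Then $\chi$ is injective on $\mu_m$. If $m=d$, then $W$ has an orthogonal basis defined over $K$.
\end{lemma}

\begin{proof}
We can choose $e$ so that $\mu_m$ is diagonal in $\GL_{n,k}$. Its weights $a_1,\ldots,a_n$ generate $\Z/m\Z$. The same weights define a subgroup $\mu_{m,R}$ of $\GL_{n,R}$, whose action gives a $\Z/m\Z$-grading of the $R$-algebra $\calO(\calT)$. The ideals $I$ and $\m_z$ are homogeneous. We can thus choose the parameters $s,w_1,\ldots,w_r$ of Proposition~\ref{prop_regular} to be homogeneous elements of $\calO(\calT)$. Up to sign, the degree of $s$ is the restriction of $\chi$ to $\mu_m$.

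By Weierstrass preparation,
\[
R_0=\widehat\calO_{\calT,z}/(w)=R[[s]]/(\pi-u(s,0)s^d)
\]
is a discrete valuation ring with basis $1,s,\ldots,s^{d-1}$ over $R$. The map $\calO(\calT)\to R_0$ is therefore surjective. Its kernel $\bigcap_j\big((w)+\m_z^j\big)$ is homogeneous, so $R_0$ inherits a grading.

This $R_0$-point of $\calT$ is an orthonormal basis $(f_1,\ldots,f_n)$ of $W\otimes_KR_0[1/\pi]$, and $f_i$ is homogeneous of degree $a_i$. Since $f_i\neq0$, each $a_i$ is a multiple of the degree of $s$. Hence the degree of $s$ generates $\Z/m\Z$, which is the first assertion. If $m=d$, the homogeneous components of $R_0[1/\pi]$ are the lines $Ks^j$. Each $f_i$ is then a scalar multiple of an element of $W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
By Lemma~\ref{lem_descent}, $K'$ is a splitting field if and only if $\calT$ has an $R_{K'}$-point. After translation by $\GL_n(R)$, such a point specializes to $z$. Part (i) now follows from Propositions~\ref{prop_regular} and~\ref{prop_stabilizer}.

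Let us prove (ii). Let $K'$ be a splitting field, with uniformizer $t$. A solution of the equation in (i) has $v(s)=1/d$, so $d$ divides $[K':K]$. Write this solution as $(s(t),w(t))$, with polynomials $s,w_i\in XR[X]$. The series $h(X)=F(s(X),w(X))$ has constant term $\pi$ and vanishes at $t$. The ring $R[[X]]/(h)$ is then regular of dimension one and surjects onto $R_{K'}$, so it equals $R_{K'}$. Hence the different of $K'|K$, which is the zero ideal for an inseparable extension, is generated by $h'(t)$. By the chain rule and Proposition~\ref{prop_regular}, its valuation is at least $\delta/d$.

To see that both bounds are attained, write $\partial F/\partial s=s^\delta b_0$ and $\partial F/\partial w_i=s^\delta b_i$ in $\widehat\calO_{\calT,z}$. At least one of $b_0,\ldots,b_r$ is a unit. For $a\in R^r$, the ring
\[
R_a=\widehat\calO_{\calT,z}/(w_i-a_is)_i=R[[s]]/\big(F(s,as)\big)
\]
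is a discrete valuation ring with uniformizer $s$, free of rank $d$ over $R$. Its fraction field, embedded in $\Kb$ in any way, is a splitting field. Its different is generated by $s^\delta(b_0+\sum a_ib_i)$. Call $a$ \emph{general} if $b_0+\sum a_ib_i$ is a unit. This is a nonempty Zariski open condition on the reduction $\widetilde a\in k^r$. For general $a$ the different has valuation $\delta/d$, and in particular the extension is separable. Finally, extensions of this field realize all multiples of $d$.

We turn to (iii). Let $L_1\subset L$ be the fixed field of $\ker\rho$. By Lemma~\ref{lem_properties} its Galois group is $G(k)$. If $K'$ is a splitting field, then $\Gal(LK'|K')$ acts trivially on $\widetilde A$, and so $L_1\subset K'$. Let $M$ be the intersection of the separable splitting fields of degree $d$. It is Galois over $K$, and $L_1\subset L_0\subset M$. We must show that $M\subset L_1$.

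Enlarging $L$ changes neither $\calT$ nor $L_1$, so we may assume that $M\subset L$. The scheme $\calT'=\calP/\Gal(L|M)$ is the frame scheme of $W_M$ over $M$. It is regular by Proposition~\ref{prop_regular}, and it is finite over $\calT$. For general $a$ the fraction field of $R_a$ contains $M$, so by \eqref{eq_points} the $R_a$-point of $\calT$ lifts to $\calT'$. This $R_a$-point defines the vector $(1,\widetilde a)$ in the Zariski tangent space $(\m_z/\m_z^2)^\vee$. That vector must then come from the Zariski tangent space of $\calT'$ at one of the finitely many points above $z$.

The scalar multiples of these vectors are Zariski dense. Hence the tangent map is surjective at some point $z'$ above $z$. Both tangent spaces have dimension $r+1$, so this map is bijective, and $\widehat\calO_{\calT,z}\to\widehat\calO_{\calT',z'}$ is surjective. An element of $\ker\rho$ acts trivially on $\calP_k$, so it fixes $z'$. It acts trivially on $\widehat\calO_{\calT,z}$, hence on $\widehat\calO_{\calT',z'}$, and hence on the subring $R_M$. This proves that $M=L_0=L_1$.

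If $L_0$ is a splitting field, then $d$ divides $[L_0:K]=|G(k)|$, so $G$ is \'etale. Conversely, if $G$ is \'etale, then $[L_0:K]=d$, and any splitting field of degree $d$ equals $L_0$.

It remains to prove (iv). By Lemma~\ref{lem_diagonalizable}, the kernel $U$ of $\chi$ has no nontrivial subgroup scheme of multiplicative type. An affine algebraic group with this property over an algebraically closed field is unipotent \cite[XVII, 4.6.1]{SGA3}. The image of $\chi$ is $\mu_\nu$ for some $\nu$. Over an algebraically closed field, every extension of a diagonalizable group by a unipotent group splits \cite[XVII, 5.1.1]{SGA3}, and so $G\cong U\rtimes\mu_\nu$.
\end{proof}

\begin{theorem}\label{thm_abhyankar}
Let $m$ be the index of $|K^\times|$ in the group generated by the norms of the nonzero elements of $A$. Then $m$ divides $d$, and the following are equivalent:
\begin{enumerate}
\item $G$ is diagonalizable;
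\item every large subspace of $A$ has an orthogonal basis defined over $K$;
\item for some $N\geqslant1$, every extension of degree divisible by $N$ is a splitting field.
\end{enumerate}
When they hold, $G\cong\mu_m$ and one can take $N=m$. Moreover, for every extension $K'$ with uniformizer $t$ and all $f_i\in A$ we then have
\begin{equation}\label{eq_orthogonal}
\Big\|\sum_{0\leqslant i<[K':K]}f_i\,t^i\Big\|=\max_i\|f_i\|\,|t|^i.
\end{equation}
\end{theorem}

\begin{proof}
The norms of the elements of $A$ are absolute values of elements of a splitting field of degree $d$, so $m$ divides $d$. If $G$ is diagonalizable, then $G\cong\mu_d$ by Theorem~\ref{thm_main}(iv), and Lemma~\ref{lem_diagonalizable} gives (ii).

Assume (ii). Over an extension of degree divisible by $m$, an orthogonal basis of $W$ can be rescaled to an orthonormal one. By Lemma~\ref{lem_descent}, (iii) holds with $N=m$, and therefore $d=m$. Expanding the $f_i$ in an orthogonal basis gives \eqref{eq_orthogonal}, since the $|t|^i$ are distinct modulo $|K^\times|$.

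Assume (iii), and suppose that $U=\ker\chi$ is not trivial. Then $p>1$ and $|U|$ is a power of $p$, so $p$ divides $d$ and $\chi^{d/p}=1$. Let $\mathcal N=I/I^2$, an equivariant line bundle on $E=G\backslash\GL_{n,k}$. The bundle $\mathcal N^{d/p}$ has a nowhere vanishing invariant section $\theta$. The class of $\pi$ is an invariant section of $\mathcal N^d$, so it is a constant multiple of $\theta^p$. It follows that the image of $u=\pi/s^d$ in $\widehat\calO_{E,z}=k[[w]]$ is a $p$-th power.

We may assume that $2d$ divides $N$. Consider the extension $K'$ of degree $N$ with valuation ring $R[[t]]/(\pi-t^N(1+t))$. It is a splitting field, so it contains a solution $(s,w)$ of $\pi=u\,s^d$. We have $s=\varepsilon\,t^{N/d}$ for a unit $\varepsilon$, and thus $1+t=u(s,w)\,\varepsilon^d$. In $R_{K'}/(t^2)=k[t]/(t^2)$ the element $s$ vanishes, so the right-hand side is a $p$-th power. As $1+t$ is not a $p$-th power in this ring, we have a contradiction. Hence $U$ is trivial and (i) holds.
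\end{proof}

For an arbitrary extension, the monodromy group scheme behaves as a Galois group would.

\begin{corollary}\label{cor_basechange}
Let $K'$ be an extension of $K$, and let $G'$ be the monodromy group scheme of $A_{K'}$ over $K'$. Then $G'$ is a subgroup scheme of $G$, and its index divides $[K':K]$.
\end{corollary}

\begin{proof}
In the notation of Lemma~\ref{lem_descent}, the ring of coefficients of $A_{K'}$ is generated by $\Lambda$ and by the image of $H$. So $\calO(G)\to\calO(G')$ is surjective, compatibly with the actions on $\widetilde A$. There is a splitting field of degree $|G'|$ over $K'$, and $|G|$ divides its degree $|G'|\,[K':K]$ over $K$.
\end{proof}

\section{Multiplicities and models of curves}

In this section we apply our results to a finite set $V$ of divisorial points, as in \ref{pt_divisorial}. We denote its monodromy group scheme by $G_V$.

\begin{point}[Degenerate points]
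Let $x$ be a divisorial point, and let $s$ be a uniformizer of its valuation ring. We say that $x$ is \emph{degenerate} if $p$ divides $m(x)$ and the residue of $\pi/s^{m(x)}$ is a $p$-th power. This depends neither on $s$ nor on $\pi$. In logarithmic geometry, non-degeneracy is the familiar condition that a model be log smooth at the generic point of the component of $x$.
\end{point}

The following result extends \cite[Proposition 2.4]{FT19}.

\begin{proposition}\label{prop_multiplicities}
The integer $m=\lcm\{m(x)\mid x\in V\}$ divides $|G_V|$. The group scheme $G_V$ is diagonalizable if and only if no point of $V$ is degenerate. In this case $G_V\cong\mu_m$, and for every extension $K'$ and every point $y$ of $X_{K'}$ above a point $x$ of $V$ we have
\[
m(y)=\frac{m(x)}{\gcd\big(m(x),[K':K]\big)}.
\]
\end{proposition}

\begin{proof}
By weak approximation, $m$ is the integer of Theorem~\ref{thm_abhyankar}. By condition (iii) of that theorem, $G_V$ is diagonalizable if and only if $G_{\{x\}}$ is so for all $x\in V$. We may thus assume that $V=\{x\}$.

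Suppose that $x$ is degenerate. Then there is $g\in K(X)$ with $|(g^p-\pi)(x)|<|\pi|$. At every point above $x$ the residue of $g/\pi^{1/p}$ is $1$, so $\|g-\pi^{1/p}\|<\|g\|$. This contradicts \eqref{eq_orthogonal}, and hence $G_V$ is not diagonalizable.

Suppose that $x$ is not degenerate, and let $K'$ have degree divisible by $m$. We show that it is a splitting field. Write $m=qm'$, with $q$ a power of $p$ and $m'$ prime to $p$. Then $K'$ contains $K(\pi^{1/m'})$. Over this field the points above $x$ are obtained by extracting an $m'$-th root of a unit. They have uniformizer $s$, multiplicity $q$, and residue field separable over that of $x$, so they are not degenerate. We are thus reduced to the case $m=q$. Write $\pi=a\,t^q$, with $t\in K'$ and $a\in R_{K'}^\times$. Let $y$ be a point of $X_{K'}$ above $x$, with ramification index $e_y$ and residue degree $f_y$. The relation $a\,(t/s)^q=\pi/s^q$ shows that $f_y\geqslant q$. Therefore
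\[
m(y)=\frac{e_y\,q}{[K':K]}\leqslant\frac{e_yf_y}{[K':K]}\leqslant1.
\]
By Theorem~\ref{thm_abhyankar}, we get $G_V\cong\mu_m$.

Finally, let $K'$ be arbitrary. By \eqref{eq_orthogonal} and weak approximation, the value group of $y$ is generated by that of $x$ and by $|K'^\times|$. This is the stated formula.
\end{proof}

\begin{theorem}\label{thm_curves}
Let $C$ be a smooth, projective, and geometrically connected curve over $K$.
\begin{enumerate}
\item If $C$ has genus at least $2$ and $L$ is its minimal field of semi-stable reduction, then $G_{\Vmin}$ is the constant group $\Gal(L|K)$.
\item Let $V$ be a nonempty set of components of the special fiber of a snc model $\calC$ of $C$, and let $m$ be the least common multiple of their multiplicities. Then $G_V$ is diagonalizable if and only if there is no $D\in V$ such that $\calC_k$ is divisible by $p$ near $D$ and $\calO(\frac1p\calC_k)|_D$ is trivial. In this case $G_V\cong\mu_m$.
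\end{enumerate}
\end{theorem}

\begin{proof}
By \cite[Lemma 5.6 and Proposition 5.8]{FT19}, the curve $C_{K'}$ has semi-stable reduction if and only if all the points above $\Vmin$ have multiplicity one. Thus $L$ is the smallest separable splitting field of $\Vmin$, and (i) follows from Theorem~\ref{thm_main}(iii).

For (ii), we must identify the degenerate components. Let $D$ have multiplicity $m_D$ divisible by $p$. Choose a rational function $s$ with $\operatorname{div}(s)=D+Z$, where $Z$ does not contain $D$. The restriction $h$ of $\pi/s^{m_D}$ to $D$ has divisor $(\calC_k-m_DD-m_DZ)|_D$. If $D$ meets a component whose multiplicity is prime to $p$, then $h$ has order prime to $p$ at an intersection point, so it is not a $p$-th power. Otherwise $\operatorname{div}(h)=p\Delta$, with $\calO_D(\Delta)\cong\calO(\frac1p\calC_k)|_D$. Then $h$ is a $p$-th power if and only if $\Delta$ is principal. We conclude by Proposition~\ref{prop_multiplicities}.
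\end{proof}

\begin{point}
The line bundle in (ii) has degree zero. For a rational component the condition can therefore be read from the weighted dual graph: such a component is degenerate if and only if $p$ divides its multiplicity and those of all its neighbors.
\end{point}

\section{Forms of discs and annuli}

In this section we study the two extreme cases of our theory, diagonalizable and \'etale monodromy, for forms of open discs and annuli.

\begin{point}[Forms]
An \emph{annulus} over $K'$ is a space $\{|a|<|T|<1\}$, with $a\in K'$ and $0<|a|<1$. A \emph{form} of an open polydisc (respectively of an annulus) is a semi-affinoid $K$-space that becomes an open unit polydisc (respectively an annulus) over a separable extension. A virtual disc or annulus in the sense of \cite{FT19} is a form over its field of constants.

The geometric reduction of a form is $k[[T_1,\ldots,T_n]]$ or $k[[S,T]]/(ST)$. A form of an annulus has \emph{two ends} if the Galois action preserves each of the ideals $(S)$ and $(T)$. \emph{Fractional discs} and \emph{fractional annuli} are the spaces $\{|T|<|\pi|^\alpha\}$ and $\{|\pi|^\beta<|T|<|\pi|^\alpha\}$, with $\alpha<\beta$ in $\Q$.
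\end{point}

\begin{lemma}\label{lem_node}
Let $K'$ be an extension of $K$ with uniformizer $t$. Let $B$ be a flat, $t$-adically complete, noetherian $R_{K'}$-algebra with $B/tB=k[[S,T]]/(ST)$. Then $S$ and $T$ have lifts such that $B=R_{K'}[[S,T]]/(ST-a)$ for some $a\in tR_{K'}$. Suppose moreover that $R_{K'}$ and $B$ have compatible gradings by a finite cyclic group, with $R$ in degree zero and $t,S,T$ homogeneous. Then the lifts can be chosen homogeneous.
\end{lemma}

\begin{proof}
We treat the graded case, which contains the other. Start with any homogeneous lifts. Suppose that $ST\equiv a$ modulo $t^j$, where $j\geqslant1$ and $a\in tR_{K'}$ is homogeneous of the same degree as $ST$. This holds for $j=1$ and $a=0$. Write
\[
(ST-a)/t^j\equiv a'+Sf+Tg\pmod t,
\]
with $a'\in R$ and $f,g\in B$. Taking homogeneous components, we may assume that the three terms have the degree of the left-hand side. Replacing $S$, $T$, $a$ by $S-t^jg$, $T-t^jf$, $a+t^ja'$ gives the congruence modulo $t^{j+1}$. In the limit $ST=a$. The ring $B$ is complete local, and the map $R_{K'}[[S,T]]/(ST-a)\to B$ is an isomorphism modulo $t$. By completeness and flatness it is an isomorphism.
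\end{proof}

\begin{point}\label{pt_trivializing}
The splitting fields of a form $X$ are exactly the extensions that trivialize it. Indeed, trivializing extensions are splitting fields by Lemma~\ref{lem_reduced}. Conversely, over a splitting field $K'$ the special fiber of $\calO^\circ(X_{K'})$ is the geometric reduction. For a polydisc, any lifts of the coordinates give $\calO^\circ(X_{K'})=R_{K'}[[T_1,\ldots,T_n]]$. For an annulus we apply Lemma~\ref{lem_node}, where $a\neq0$ because $\calO^\circ(X_{K'})$ is a domain. Theorem~\ref{thm_main} thus describes all the extensions that trivialize $X$.
\end{point}

\begin{theorem}\label{thm_forms}
Let $X$ be a form of an open polydisc of dimension $n$, or a form of an annulus with two ends. Its monodromy group scheme is diagonalizable if and only if $X$ is isomorphic to one of the following spaces:
\begin{enumerate}
\item a product of $n$ fractional discs;
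\item the product of $\{|T^q-\pi|<|\pi|\}$, where $q>1$ is a power of $p$, with $n-1$ fractional discs;
\item a fractional annulus.
\end{enumerate}
\end{theorem}

\begin{proof}
Fractional discs and annuli are trivialized by every extension of sufficiently divisible degree. An extension of degree divisible by $q$ contains an element $b$ with $|b^q-\pi|<|\pi|$, and then $\{|T^q-\pi|<|\pi|\}$ becomes the disc $\{|T-b|<|b|\}$. By Theorem~\ref{thm_abhyankar}, the spaces in the list have diagonalizable monodromy.

Conversely, assume that $X$ has monodromy $\mu_d$, and let $A=\calO^\circ(X)[1/\pi]$. The field $K'=K(t)$, where $t^d=\pi$, trivializes $X$. The decomposition $A_{K'}=\bigoplus At^i$ is a grading by $\Z/d\Z$. By \eqref{eq_orthogonal}, it induces gradings on $B=\calO^\circ(X_{K'})$ and on $B/tB=\widetilde A$. Every homogeneous element of $B$ has the form $f/t^j$ with $f\in A$.

Suppose first that $X$ is a form of a polydisc. The degrees of the homogeneous units of $\widetilde A$ form a subgroup of $\Z/d\Z$, of order $q$ say. Choose a homogeneous unit $y$ of degree $-d/q$ with value $1$ at the closed point. Let $\mathfrak n$ be the ideal generated by the homogeneous non-units. Every element of degree zero is congruent to a constant modulo $\mathfrak n$, and so
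\[
\widetilde A/\mathfrak n=k[y]/(y^q-1).
\]
This ring is local, and hence $q$ is a power of $p$.

If $q=1$, then $\mathfrak n$ is the maximal ideal, so $\widetilde A$ has a homogeneous regular system of parameters. We lift it to homogeneous elements $f_i/t^{j_i}$ of $B$. By \ref{pt_trivializing} these are coordinates on $X_{K'}$. The $K$-morphism $(f_1,\ldots,f_n)$ from $X$ to $\prod\{|T_i|<|\pi|^{j_i/d}\}$ is an isomorphism over $K'$, and hence over $K$.

If $q>1$, then $y-1$ spans the one-dimensional cotangent space of $\widetilde A/\mathfrak n$. It can thus be completed to a regular system of parameters of $\widetilde A$ by homogeneous elements of $\mathfrak n$. Lift $y$ to $f_1/t^{d/q}$, and the other parameters to $f_i/t^{j_i}$. The condition $|T_1/t^{d/q}-1|<1$ is equivalent to $|T_1^q-\pi|<|\pi|$. So $(f_1,\ldots,f_n)$ is an isomorphism onto a space of type (ii).

Suppose now that $X$ is a form of an annulus with two ends. Over a Galois trivializing extension $L$, write $\calO^\circ(X_L)=R_L[[S,T]]/(ST-a)$. The reduction of each conjugate of $S$ generates the ideal $(S)$ of $\widetilde A$. The product of these conjugates lies in $\calO^\circ(X)$, so its reduction has degree zero, and the annihilator of this reduction is $(T)$. Thus $(T)$ is a homogeneous ideal, and so is $(S)$ by symmetry. Since $\widetilde A$ is local, both ideals have homogeneous generators. By Lemma~\ref{lem_node}, the annulus $X_{K'}$ has a homogeneous coordinate $f/t^j$. Then $f$ is an isomorphism from $X$ onto a fractional annulus.
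\end{proof}

At the opposite extreme we find the discs arising from good reduction. The proof adapts to semilinear actions the usual patching argument of the local lifting problem, for which see \cite{BM00}.

\begin{theorem}\label{thm_etale_discs}
For a form $X$ of the open disc, the following are equivalent:
\begin{enumerate}
\item the monodromy group scheme of $X$ is \'etale;
\item there is a smallest extension of $K$ trivializing $X$;
\item $X$ is isomorphic to a connected component of $C^{\mathrm{an}}\setminus\Vmin$, for some curve $C$ of genus at least $2$ with potentially good reduction.
\end{enumerate}
\end{theorem}

\begin{proof}
Conditions (i) and (ii) are equivalent by Theorem~\ref{thm_main}(iii). Assume (iii), and let $L$ be the minimal field of good reduction of $C$. The group $\Gal(L|K)$ acts faithfully on the smooth reduction of $C_L$, and $X_L$ is the residue disc of a fixed point. The action on the completed local ring $\widetilde A$ of this point is faithful. So $L=L_0$, and (ii) holds.

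Assume (i), and put $L=L_0$ and $\Gamma=\Gal(L|K)$. Then $\Gamma$ acts semilinearly on $B=\calO^\circ(X_L)=R_L[[T]]$, and faithfully on $k[[T]]$. Let $\tau=\prod_\sigma\sigma(T)$. Its reduction is a uniformizer of $k[[T]]^\Gamma$, and $B$ is finite and free over $R_L[[\tau]]$.

By the theorem of Katz and Gabber \cite[Theorem 1.4.1]{Kat86}, there is a $\Gamma$-cover $Y\to\PP^1_k$ of smooth connected curves that is \'etale over $\mathbb G_m$, tame over $\infty$, and given by $k[[T]]$ over the completion at $\tau=0$. Its restriction to $\PP^1_k\setminus\{0\}$ is tame. It therefore lifts to a finite flat $\Gamma$-cover of $\operatorname{Spf}R\{\tau^{-1}\}$, \'etale away from the section $\infty$ \cite[XIII, \S2]{SGA1}. We extend scalars to $R_L$ and let $\Gamma$ act diagonally.

For each $j\geqslant1$, this cover and the ring $B$ give two finite \'etale algebras over $(R_L/\varpi^j)((\tau))$ that lift $k((T))$. There is a unique isomorphism between these lifts. By uniqueness it respects the semilinear actions of $\Gamma$, and it is compatible with varying $j$. We glue along these isomorphisms \cite{BL95} and apply Grothendieck's existence theorem. We obtain a finite flat morphism $\mathcal Y\to\PP^1_{R_L}$ with a compatible semilinear action of $\Gamma$. The special fiber of $\mathcal Y$ is $Y$, so $\mathcal Y$ is smooth. Its completed local ring above $0$ is $B$, with the given action.

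To increase the genus, choose a prime $\ell$ not dividing $p\,|\Gamma|$. Take a cyclic cover $\mathcal Z\to\PP^1_R$ of degree $\ell$, \'etale over $0$ and $\infty$, with $\mathcal Z$ smooth of genus at least $2$. The two covers have coprime degrees and disjoint branch loci on the special fiber. Hence $\mathcal Y\times_{\PP^1_R}\mathcal Z$ is a smooth curve over $R_L$, with geometrically connected fibers of genus at least $2$. The group $\Gamma$ fixes each of its closed points above $0$, and the completed local ring at such a point is again $B$. By Galois descent, the generic fiber comes from a curve $C$ over $K$. The minimal triangulation of $C$ is its unique point of positive genus, and $X=X_L/\Gamma$ is a component of the complement of this point.
\end{proof}

\section{A valuative criterion for wild stacks}

In this section we show that the limits in a proper moduli problem are also governed by a potentially split norm.

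\begin{theorem}\label{thm_stacks}
Let $\calM$ be a proper algebraic stack over $R$ with finite diagonal, let $\xi\in\calM(K)$, and let $\xi_0\in\calM(k)$ be its limit. There is a potentially split norm whose splitting fields are the extensions $K'$ such that $\xi_{K'}$ extends to $R_{K'}$, and whose monodromy group scheme is a subgroup scheme of $\underline\Aut(\xi_0)$. In particular, $\xi$ extends over a separable extension whose degree divides $|\underline\Aut(\xi_0)|$ and divides the degree of every other extension over which $\xi$ extends.
\end{theorem}

\begin{proof}
We first check that $\xi$ extends over some separable extension. There is a finite surjective morphism from a scheme to $\calM$ \cite[Theorem 2.7]{EHKV01}, so $\xi$ extends over some extension $K_1$. Let $Z\to\calM$ be a smooth surjection from an affine scheme of finite type. As $R_{K_1}$ is strictly henselian, the extended point lifts to $Z$. Consider the $\Kb$-points of the smooth $K$-scheme $Z\times_{\calM,\xi}\Spec K$ whose image in $Z$ is integral. They form a nonempty set that is open for the valuation topology. Separable points are dense in a smooth scheme for this topology, so this set contains one.

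Choose then a Galois extension $L$, with group $\Gamma$, and an extension $\xi'\in\calM(R_L)$ of $\xi_L$. The groupoid $\mathcal I=\Spec R_L\times_\calM\Spec R_L$ is finite over $R_L\otimes_RR_L$. The descent datum of $\xi_L$ is a morphism of groupoids $\Spec(L\otimes_KL)\to\mathcal I$. Let $H'$ be the image of $\calO(\mathcal I)$ in $L\otimes_KL=\Map(\Gamma,L)$. It contains $R_L\otimes_RR_L$ and is finite over it, so it lies in $\Map(\Gamma,R_L)$.

Compatibility with inversion shows that $H'$ is stable under the exchange $\iota$ of the two factors, which is given by $(\iota f)(\sigma)=\sigma(f(\sigma^{-1}))$. Compatibility with composition shows that for every $f\in H'$ there are $f_i,f_i'\in H'$ such that
\begin{equation}\label{eq_coproduct}
f(\sigma\tau)=\sum_if_i(\sigma)\,\sigma\big(f_i'(\tau)\big)\qquad\text{for all }\sigma,\tau\in\Gamma.
\end{equation}

Take $A=L$, and identify $A_L$ with $L\otimes_KL$, with the scalars and $\Gamma$ acting on the first factor. Then $(\sigma\cdot f)(\tau)=\sigma(f(\sigma^{-1}\tau))$, and \eqref{eq_coproduct} gives
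\[
\sigma\cdot f=\sum_i(\iota f_i)(\sigma)\,f'_i.
\]
So $H'$ is a $\Gamma$-stable $R_L$-lattice of $A_L$. Declaring one of its bases $(e_j)$ to be orthonormal defines a potentially split norm on $A$. The same formula shows that the entries of its cocycle $c$ lie in $H'$. So do those of $c^{-1}$, because $\det c$ is invertible in an integral extension of $H'$. Thus the ring of coefficients $H$ is contained in $H'$. Conversely,
\[
(\iota e_j)(\sigma)=(\sigma\cdot e_j)(1)=\sum_ie_i(1)\,c_{ij}(\sigma).
\]
Hence $H$ contains the elements $\iota e_j$, which generate $H'$ over $1\otimes R_L$. We conclude that $H=H'$.

The fiber of $\mathcal I$ over the closed point of $\Spec(R_L\otimes_RR_L)$ is $\underline\Aut(\xi_0)$. Since $\calO(\mathcal I)\to H$ is surjective, $G$ is a closed subscheme of this fiber. It is a subgroup scheme, because the composition of $\mathcal I$ induces \eqref{eq_coproduct}, which for the entries of $c$ reads $c(\sigma\tau)=c(\sigma)\sigma(c(\tau))$ and reduces to the product of matrices.

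Finally, let $K'$ be an extension of $K$, with $L'$ and $\Lambda$ as in Lemma~\ref{lem_descent}. As $\calM$ is separated, $\xi'_{R_{L'}}$ is the only extension of $\xi_{L'}$. By flat descent, $\xi_{K'}$ extends to $R_{K'}$ if and only if the descent datum of $\xi_{L'}$ relative to $L'|K'$ extends over $\Lambda$. The cocycle condition is automatic here, as it can be checked after inverting $\pi$. Since $\mathcal I$ is affine, the descent datum extends if and only if $H$ maps into $\Lambda$. By Lemma~\ref{lem_descent}, this means that $K'$ is a splitting field. The last assertion follows from Theorem~\ref{thm_main}(ii).
\end{proof}

\section{Some wild examples}\label{sec_examples}

In this section we assume that $p>1$, and we compute a few monodromy group schemes.

\begin{point}[Three points of multiplicity $p$]
For $\lambda\in\{0,1/p,1\}$, let $x_\lambda$ be the type 2 point of $\PP^1_K$ defined by the disc of center $\pi^{1/p}$ and radius $|\pi|^{(1+\lambda)/p}$. All the $p$-th roots of $\pi$ lie in the corresponding open disc. So $x_\lambda$ has a single preimage over $\Kb$, and at this point $v(T)=1/p$ and $v(T^p-\pi)=1+\lambda$. In the terminology of \cite{Mac36}, the points $x_{1/p}$ and $x_1$ are augmentations of the Gauss valuation $x_0$ by the key polynomial $T^p-\pi$. All three points therefore have multiplicity $p$.
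\begin{enumerate}
\item The point $x_0$ is not degenerate, as the residue of $\pi/T^p$ generates its residue field. Its monodromy group scheme is $\mu_p$, and every extension of degree $p$ is a splitting field.
\item The point $x_1$ is split by $K(\pi^{1/p})$, so its monodromy group scheme has order $p$. The Galois action on the residue of $(T-\pi^{1/p})/\pi^{2/p}$ is trivial, so this group scheme is connected. Since $x_1$ is degenerate, it is $\alpha_p$. There is no smallest splitting field, and Abhyankar's lemma fails.
\item A splitting field of $x_{1/p}$ has an orthonormal family of the form $\big(1,(T-a)/b\big)$, and $|b|$ is then the radius $|\pi|^{1/p+1/p^2}$. Conversely, $K(\pi^{1/p^2})$ is a splitting field. The monodromy group scheme thus has order $p^2$, which is larger than the multiplicity.
\end{enumerate}
\end{point}

\begin{point}[An elliptic curve]
Let $K$ have mixed characteristic $(0,2)$, with $v(2)\equiv1\pmod3$. As shown in \cite[9.2]{FT19}, the curve $y^2=x^3+\pi$ has reduction type $\mathrm{II}$ and acquires good reduction over $K(\sqrt\pi)$. This is the smallest field of good reduction, so the point of genus one has monodromy $\Z/2\Z$.

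The principal component of the minimal snc model has multiplicity $6$ and meets a component of multiplicity $1$. By Theorem~\ref{thm_curves}(ii), its monodromy group scheme is $\mu_6$. With $t^6=\pi$, $x=t^2X$, and $y=t^3Y$, its geometric reduction is the curve $Y^2=X^3+1$, which is cuspidal in characteristic $2$. The degree $6$ predicted by the tame theory and the actual degree $2$ are thus the orders of the monodromy group schemes of two different points.
\end{point}

\begin{point}[Open questions]
We do not know which group schemes $U\rtimes\mu_\nu$ occur as monodromy group schemes over a given field $K$. We also have no explicit list of the forms of the disc whose monodromy has a nontrivial unipotent part, although Theorem~\ref{thm_main} applies to all of them.
\end{point}

\end{document}
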